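\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\CC}{\mathsf{C}}
\renewcommand{\d}{\mathsf{d}}
\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\f}{\frac}
\newcommand{\p}{\partial}
\newcommand{\hh}{\tfrac12}
\newcommand{\Diff}{\on{Diff}}
\newcommand{\PSL}{\on{PSL}}
\newcommand{\vol}{\on{vol}}
\newcommand{\Liou}{\on{Liou}}
\newcommand{\Eul}{\on{Eul}}

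\begin{document}
\sloppy

\title[A Duistermaat--Heckman theorem for Virasoro spaces]{Liouville measures and a Duistermaat--Heckman theorem for Hamiltonian Virasoro spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the formal expression $e^{-H}e^\omega$ defines a measure on the $C^1$-completion of every connected Hamiltonian Virasoro space of finite type, where $H$ generates the rotations. Up to a constant, it is the only measure satisfying the classical KMS condition. For proper actions of Hamiltonian type, meaning actions of the diffeomorphism group with proper moment map, we classify the spaces on which $H$ is bounded below. If the critical set of $H$ is compact, these are exactly the spaces of finite mass, and the mass is given by the Duistermaat--Heckman fixed point formula. For the moduli spaces of hyperbolic surfaces with ideal boundary, we conclude that the symplectic form of Alekseev and Meinrenken determines the path integral of Jackiw--Teitelboim gravity in every topology, with the Saad--Shenker--Stanford partition function as its mass.
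\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\CC$ be a disjoint union of circles $\CC_j=\R/\beta_j\Z$, $j=1,\ldots,r$. A \emph{Hamiltonian Virasoro space} is an infinite-dimensional symplectic manifold $(M,\omega)$ with an action of the universal cover of $\prod_j\Diff_+(\CC_j)$, whose moment map is given by a Hill operator $\f{d^2}{dx^2}+T$ on $\CC$. The rotation of $\CC$ at unit speed is generated by the \emph{energy}
\[ H=-\int_\CC T\,dx.\]
The homogeneous examples include the coadjoint orbits of the Virasoro group, on which $H$ is the Schwarzian action. Alekseev and Meinrenken \cite{AM2} proved that the moduli space $\M(\Sigma)$ of hyperbolic structures with ideal boundary $\p\Sigma=\CC$ is another example. In this case the formal integral
\begin{equation}\label{eq:formal} Z=\int_M e^{-H}e^{\omega}\end{equation}
is the partition function of Jackiw--Teitelboim (JT) gravity on $\Sigma$ at inverse temperatures $\beta_j$.

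The purpose of this paper is to show that the integrand of \eqref{eq:formal} is an actual measure, that it is determined by $\omega$ and $H$, and that its mass obeys the Duistermaat--Heckman theorem. On a connected symplectic manifold of finite dimension, the multiples of $e^{-H}\omega^n/n!$ are characterized by the \emph{classical KMS condition} \cite{GV,DW}
\begin{equation}\label{eq:kms} \int\{f,g\}\,d\mu=\int g\,\{f,H\}\,d\mu.\end{equation}
This condition does not mention a form of top degree. We impose it for functions $f$ that are invariant under the diffeomorphisms fixing a finite set $P\subseteq \CC$, while $g$ may also depend on first derivatives along $P$. On the Teichm\"uller space of $\Sigma$, typical $f$ are lengths of closed geodesics and cross-ratios of boundary points. Solutions of \eqref{eq:kms} will be called \emph{Gibbs measures} (Definition \ref{def:gibbs}). They live on the completion $\ol M$ obtained by allowing diffeomorphisms of class $C^1$. Throughout, $M$ is assumed to be connected and \emph{of finite type}, which is a way of saying that its orbits have finite codimension (Definition \ref{def:finite}).

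\bigskip\noindent{\bf Theorem A.} There is a non-zero Gibbs measure $\mu$ on $\ol M$, and every Gibbs measure is a constant multiple of $\mu$.
\bigskip

Nothing is assumed here about the image of the moment map. The finite-dimensional marginals of $\mu$ are given by a formula \eqref{eq:marginal} which is the same for all $M$. This fixes the constant, and we define $Z=\mu(\ol M)$.

\bigskip\noindent{\bf Theorem B.} Suppose that the action descends to $\prod_j\Diff_+(\CC_j)$, that the moment map is proper, and that the critical set of $H$ is compact. Then $Z$ is finite if and only if $H$ is bounded below. In this case,
\[ Z=\sum_F e^{-H(F)}\int_F\f{e^\omega}{\Eul_\zeta(\nu_F)},\]
a sum over the components of the critical set.
\bigskip

The normal bundles $\nu_F$ have infinite rank, and $\Eul_\zeta$ is the equivariant Euler class with its infinite product $\zeta$-regularized. The left hand side is the mass of a positive measure. The proof uses a classification, which reduces these spaces to finite dimensions.

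\bigskip\noindent{\bf Theorem C.} Suppose that the action descends to $\prod_j\Diff_+(\CC_j)$, that the moment map is proper, and that $H$ is bounded below. Then, for some $k$,
\[ M\cong\big(\PSL(2,\R)\backslash\Diff_+(S^1)\big)^k\times \big(Y\times\Diff_+(S^1)^{r-k}\big)/(S^1)^{r-k},\]
where $Y$ is a finite-dimensional Hamiltonian $(S^1)^{r-k}$-space with proper moment map. It is the set of points of $M$ at which $T$ is locally constant.
\bigskip

The moduli spaces $\M(\Sigma)$ need not have proper moment map, but our computation of $Z$ applies to them as well. Let $V_{g,r}(\ell_1,\ldots,\ell_r)$ denote Mirzakhani's Weil--Petersson volumes \cite{Mi}, taken in the orbifold sense.

\bigskip\noindent{\bf Theorem D.} Let $\Sigma$ be connected, of genus $g$, with $r\ge1$ boundary circles. The Gibbs measure of $\M(\Sigma)$ is finite, of mass $2^{3\chi(\Sigma)/2}Z_{g,r}$, where
\[ Z_{0,1}=\f{e^{\pi^2/\beta}}{4\sqrt\pi\,\beta^{3/2}},\qquad Z_{0,2}=\f{\sqrt{\beta_1\beta_2}}{2\pi(\beta_1+\beta_2)},\]
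and, if $\chi(\Sigma)<0$,
\[ Z_{g,r}=\int_{\R_{>0}^r}V_{g,r}(\ell_1,\ldots,\ell_r)\prod_{j=1}^r\f{e^{-\ell_j^2/4\beta_j}}{\sqrt{4\pi\beta_j}}\ \ell_j\,d\ell_j.\]
In particular, the completion of $\M(\Sigma)$ carries exactly one Gibbs probability measure.
\bigskip

The $Z_{g,r}$ are the amplitudes of Saad--Shenker--Stanford \cite{SSS}, including the relative normalization of the disk and the cylinder. The factor $2^{3\chi/2}$ is a shift of their topological coupling constant.

The idea of evaluating \eqref{eq:formal} by localization is due to Stanford--Witten \cite{SW}. It was developed further, at a formal level, by Alekseev--Shatashvili \cite{AS} and Maxfield \cite{Ma} for coadjoint orbits, and in \cite{SSS,Eb} for moduli spaces. On the rigorous side, Bauerschmidt--Losev--Wildemann \cite{BLW}, following Belokurov--Shavgulidze \cite{BS}, constructed measures for the coadjoint orbits through constant potentials, computed their masses, and characterized them by a change of variables formula; see \cite{Lo} for their correlation functions. That characterization uses post-composition on the group $\Diff_+(S^1)$, rather than the symplectic form. Alekseev--Chekeres--Youmans \cite{ACY} showed that the hyperbolic orbits become Gaussian in Darboux coordinates. Our results settle the question for all coadjoint orbits. Exactly one orbit without a constant potential has finite mass (Corollary \ref{cor:orbits}). For finite-dimensional groups, the corresponding classification is due to Neeb \cite{Ne}.

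For hyperbolic surfaces, the finite-dimensional spaces that we use are moduli spaces of crowned surfaces. Our functions $\lambda$ and $W$ are then Penner's $\lambda$-lengths \cite{Pe} and the Goncharov--Shen potential \cite{GSh}, and the measures $e^{-W}\vol$ are of the kind introduced by Goncharov--Sun \cite{GS1} as \emph{exponential volumes}. Chekhov \cite{Ch} related crowns to the Schwarzian action, and Ovsienko--Tabachnikov \cite{OT} used polygons with an odd number of sides to discretize a Virasoro orbit. The kernel attached to an arc corresponds to the boundary propagator of Kitaev--Suh \cite{KS} and Yang \cite{Ya}. The recent preprint \cite{GS2}, which we have not been able to compare in detail, relates exponential volumes to probabilistic moduli spaces. We claim no priority for the existence of a Brownian measure on $\M(\Sigma)$ of mass $Z_{g,r}$, which can also be assembled from \cite{ACY,AM2,BLW}. The new content of Theorem D is that the symplectic structure admits no other measure.

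Here is an outline of the argument. Let $P$ have an odd number of points on each circle. We show that an open subset of $M$, modulo the diffeomorphisms fixing $P$, is a finite-dimensional symplectic manifold $X_P$. The form $\omega$ is the sum of its symplectic form and of a universal 2-form attached to the arcs between the points of $P$. The KMS condition determines the marginal of $\mu$ along $P$, except for the joint law of one positive number $\lambda_I$ for each arc $I$. Brownian motion supplies a consistent choice of these laws, which gives existence. For uniqueness we subdivide the arcs. On $\ol M$ the number $\lambda_I$ of a short arc is asymptotic to its length, so the undetermined data become deterministic in the limit. A central limit theorem then identifies the measure.

Section \ref{sec:spaces} contains the definitions. The spaces $X_P$ are constructed in Section \ref{sec:quotients}, and Theorem A is proved in Section \ref{sec:gibbs}. Theorems C, B and D are proved in Sections \ref{sec:positive}, \ref{sec:dh} and \ref{sec:jt}, respectively.

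\section{Hamiltonian Virasoro spaces}\label{sec:spaces}

\subsection{Hill operators}
We regard functions on $\CC_j$ as periodic functions on $\R$. Let $\D$ be the group of tuples of increasing diffeomorphisms $F_j$ of $\R$ with $F_j(x+\beta_j)=F_j(x)+\beta_j$. It acts from the right on Hill potentials $T\in C^\infty(\CC)$ by
\[ T\cdot F=(F')^2\,T\circ F+\hh\mathcal S(F),\]
where $\mathcal S$ is the Schwarzian derivative. The infinitesimal action of a vector field $v$, with flow $x+tv(x)+\ldots$, is
\[ D_Tv=\hh v'''+2Tv'+T'v.\]
On an interval, the kernel of $D_T$ is spanned by the products of two solutions of $\psi''+T\psi=0$.

Let $\psi_x$ be the solution with $\psi_x(x)=0$, $\psi_x'(x)=1$, and put $\lambda(x,y)=\psi_x(y)=-\lambda(y,x)$. Since solutions transform as densities of weight $-\hh$,
\begin{equation}\label{eq:transform}
\lambda_{T\cdot F}(x,y)=\f{\lambda_T(F(x),F(y))}{\sqrt{F'(x)F'(y)}}.
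\end{equation}
The constancy of the Wronskian of $\psi_x,\psi_y$ gives
\begin{equation}\label{eq:wronskian}
\f{\psi_x'(p)}{\psi_x(p)}-\f{\psi_y'(p)}{\psi_y(p)}=\f{\lambda(x,y)}{\lambda(x,p)\lambda(p,y)}.
\end{equation}

An interval $I=[x,y]$ is \emph{disconjugate} if $\psi_x>0$ on $(x,y]$. By Sturm's theorem, its subintervals are then disconjugate as well. We write $\lambda_I=\lambda(x,y)$ and $L_I=\log\lambda_I$. The function
\[ e^{-u/2}=(\psi_x-\psi_y)/\lambda_I\]
is the positive solution on $I$ that equals $1$ at both ends. Thus $u(x)=u(y)=0$, and
\begin{equation}\label{eq:u}
T=\hh u''-\tfrac14(u')^2,\qquad \lambda(s,t)=e^{-(u(s)+u(t))/2}\int_s^te^u\qquad(s,t\in I).
\end{equation}
This identifies the disconjugate potentials on $I$ with the smooth functions $u$ vanishing at both ends.

\subsection{Spaces of finite type}
\begin{definition}
A \emph{Hamiltonian Virasoro space} is a Fr\'echet manifold $M$ with a smooth right action of $\D$, an invariant weak symplectic form $\omega$, and a smooth equivariant map $T\colon M\to C^\infty(\CC)$ such that
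\begin{equation}\label{eq:moment} \iota(v_M)\omega=-\d\int_\CC Tv\end{equation}
for all vector fields $v$ on $\CC$.
\end{definition}
This is the notion used in \cite{AM2}, written as a right action. We refer to $T$ as the moment map. The energy $H$ is the Hamiltonian of $\p=\p/\p x$.

A \emph{partition} is a finite set $P\subseteq\CC$ meeting every component. It is \emph{odd} if it has an odd number of points on each component. Its \emph{arcs} are the closed intervals between consecutive points of its lift to $\R$, up to translation by the period. (A single point on $\CC_j$ gives one arc, of length $\beta_j$.) Let $\D_P\subseteq\D$ be the subgroup fixing the lift of $P$ pointwise, and let $\D_P^1\subseteq\D_P$ be the subgroup on which, in addition, $F'=1$ along $P$. Both groups are convex, hence connected, and
\[ \D_P/\D_P^1=\R^P,\qquad F\mapsto(\tau_p)=(\log F'(p)).\]

Let $M_P\subseteq M$ be the open, $\D_P$-invariant subset where all arcs of $P$ are disconjugate. The group $\D^1_P$ acts on the function $u$ of each arc by
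\begin{equation}\label{eq:uaction} u\mapsto u\circ F+\log F',\end{equation}
that is, by composing the primitive of $e^u$ with $F$. In particular it acts freely on $M_P$.

\begin{definition}\label{def:finite}
The space $M$ is \emph{of finite type} if for every partition $P$ the quotient
\[ A_P=M_P/\D_P^1\]
is a finite-dimensional manifold, and $\pi_P\colon M_P\to A_P$ is a smooth principal bundle.
\end{definition}
This is a global version of the condition of transversal finite-dimensionality in \cite{AM1}.

\begin{examples}\label{ex:finite}
Note that $\D/\D_P^1$ is the finite-dimensional manifold of 1-jets of diffeomorphisms along $P$.
\begin{enumerate}
\item Coadjoint orbits $\D_T\backslash\D$ are of finite type. The stabilizer $\D_T$ is a closed subgroup of $\wt{\on{SL}}(2,\R)^r$, see \cite[Section 3]{AM1}. It acts freely and properly on the relevant open set of 1-jets, because the jets at the two ends of a disconjugate arc determine a basis of solutions.
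\item Suppose $M=(Y\times\D)/\R^r$, where $\R^r\subseteq\D$ are the translations, acting on a finite-dimensional manifold $Y$. Then $M$ is of finite type, with $A_P$ an open subset of $(Y\times\D/\D_P^1)/\R^r$.
\end{enumerate}
By \cite[Sections 2.4 and 8.2]{AM2}, the Teichm\"uller and moduli spaces of $\Sigma$ are of the first form if $\Sigma$ is a disk, and of the second form otherwise.
\end{examples}

From now on, $M$ is connected and of finite type. For $P\subseteq Q$ we have $M_P\subseteq M_Q$. We denote by $A_{Q|P}=M_P/\D_Q^1$ the corresponding open subset of $A_Q$. It is a fiber bundle over $A_P$, with fiber $\D_P^1/\D_Q^1$.

\subsection{The completion}
Define $\ol\D$ and $\ol\D{}^1_P$ as before, using diffeomorphisms of class $C^1$, and let
\[ \ol M=M\times_\D\ol\D.\]
We write its elements as $m\cdot F$. An interval $I$ is disconjugate for $m\cdot F$ if $F(I)$ is disconjugate for $m$. This defines subsets $\ol M_P$, and any sequence of partitions with mesh tending to zero gives a covering of $\ol M$. The functions $\lambda(x,y)$ extend to $\ol M$ by \eqref{eq:transform}.

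Since $\ol\D=\D\cdot\ol\D{}^1_P$, we have $\ol M_P=M_P\times_{\D_P^1}\ol\D{}^1_P$. Hence $\pi_P$ extends to a map $\ol M_P\to A_P$, and $\ol M_P=\pi_Q^{-1}(A_{Q|P})$ for $P\subseteq Q$. We equip $\ol M$ with the $\sigma$-algebra generated by the \emph{cylinder sets} $\pi_P^{-1}(B)$, for Borel sets $B\subseteq A_P$. A cylinder set for $P$ is also one for every $Q\supseteq P$.

Let $C_0(I)$ be the space of continuous functions on $I$ vanishing at both ends. By \eqref{eq:uaction}, the function $u$ of an arc extends to a map $\ol M_P\to C_0(I)$, and the formula for $\lambda$ in \eqref{eq:u} remains valid.

\begin{lemma}\label{lem:fiber}
The functions $u$ identify each fiber of $\pi_P\colon\ol M_P\to A_P$ with $\prod_I\{u\in C_0(I)\colon\int_Ie^u=\lambda_I\}$.
\end{lemma}
\begin{proof}
Let $m\in M_P$ be a point of the fiber, with function $u_m$ on $I=[x,y]$. For $u$ in the given set, the equation $\int_x^{F(s)}e^{u_m}=\int_x^se^u$ defines a unique $C^1$-diffeomorphism $F$ of $I$, and $F'=1$ at both ends.
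\end{proof}

\section{Finite-dimensional symplectic quotients}\label{sec:quotients}

\subsection{The potential}
For $p\in P$, with neighbors $p^-<p<p^+$ in the lift of $P$, put
\[ W_p=\f{\lambda(p^-,p^+)}{\lambda(p^-,p)\lambda(p,p^+)},\qquad W_P=\sum_{p\in P}W_p.\]
By \eqref{eq:transform}, the $W_p$ and $L_I$ are functions on $A_P$, and $\tau\in\R^P$ acts on them by
\begin{equation}\label{eq:torus}
W_p\mapsto e^{\tau_p}W_p,\qquad L_{[x,y]}\mapsto L_{[x,y]}-\hh(\tau_x+\tau_y).
\end{equation}
Differentiating $e^{-u/2}=(\psi_x-\psi_y)/\lambda_I$ at the ends of the two arcs adjacent to $p$, and using \eqref{eq:wronskian}, we obtain
\begin{equation}\label{eq:kink}
W_p=\hh\big(u'(p+0)-u'(p-0)\big)+\f1{\lambda(p^-,p)}+\f1{\lambda(p,p^+)}.
\end{equation}

\subsection{The 2-form of an arc}
On the space of disconjugate potentials on $I=[x,y]$, consider the closed 2-form
\[ \varpi_I=\f14\int_I\d u\wedge\d u',\qquad \varpi_I(\delta_1,\delta_2)=\f12\int_I\delta_1\delta_2'.\]
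Here tangent vectors are described by the variation $\delta$ of $u$. The corresponding variations of $T$ and $\lambda_I$ are $\delta T=\hh(\delta''-u'\delta')$ and $\delta\lambda_I=\int_Ie^u\delta$.

\begin{lemma}\label{lem:contraction}
For any vector field $v$ on $I$, let $\delta_v$ be the tangent vector with $\delta_vT=D_Tv$. Then
\[ \varpi_I(\delta_v,\delta)=-\int_Iv\,\delta T+\hh\big[v\delta'\big]_x^y+\hh\big[vu'+v'\big]_x^y\ \delta L_I.\]
\end{lemma}
\begin{proof}
Put $z=vu'+v'$ and $\gamma(s)=\int_x^se^u$. The operator $\delta\mapsto\hh(\delta''-u'\delta')$ takes $z$ to $D_Tv$, and it annihilates $1$ and $\gamma$. Hence
\[ \delta_v=z-z(x)-[z]_x^y\ \gamma/\lambda_I.\]
The lemma now follows from $\hh\int z\delta'=-\int v\,\delta T+\hh[v\delta']_x^y$, together with $\int\delta'=0$ and $\int\gamma\delta'=-\delta\lambda_I$.
\end{proof}

Consider the closed 2-form
\[ \Omega_P=\omega-\sum_I\varpi_I\]
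on $M_P$, where the sum is over the arcs of $P$. Let $w$ be a tangent vector to $M_P$, inducing the variation $\delta$ of $u$. By \eqref{eq:moment} and the lemma,
\begin{equation}\label{eq:contraction}
\Omega_P(v_M,w)=-\hh\sum_{I=[x,y]}\Big(\big[v\delta'\big]_x^y+\big[vu'+v'\big]_x^y\ \d L_I(w)\Big).
\end{equation}
This vanishes if $v=v'=0$ along $P$. Hence $\Omega_P$ is basic for the action of $\D_P^1$, and we regard it as a closed 2-form on $A_P$. We record two special cases of \eqref{eq:contraction}. The generating vector field of $\tau\in\R^P$ satisfies
\begin{equation}\label{eq:taucontraction}
\iota(\tau)\Omega_P=-\hh\sum_{I=[x,y]}(\tau_y-\tau_x)\,\d L_I.
\end{equation}
If $\d L_I(w)=0$ for all $I$, then \eqref{eq:kink} shows that for every $v$,
\begin{equation}\label{eq:wcontraction}
\Omega_P(v_M,w)=\sum_{p\in P}v(p)\,\d W_p(w).
\end{equation}

\subsection{Splitting of the symplectic form}
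Suppose $P$ is odd, with $n$ points in total. Then $\tau\mapsto(\tau_x+\tau_y)_{[x,y]}$ is an isomorphism $\R^P\to\R^n$. By \eqref{eq:torus}, the quotient $X_P=M_P/\D_P=A_P/\R^P$ is a manifold, and
\[ A_P=X_P\times\R^n\]
with the $L_I$ as coordinates on the second factor. Numbering the arcs of each circle consecutively, put
\begin{equation}\label{eq:omega0}
\Omega_0=\sum_{\text{circles}}\ \sum_{i<k}(-1)^{k-i}\,\d L_i\wedge\d L_k.
\end{equation}

\begin{theorem}\label{th:splitting}
For odd $P$ there is a symplectic form $\omega_P$ on $X_P$ such that $\Omega_P=\omega_P+\Omega_0$. Thus, on $M_P$,
\begin{equation}\label{eq:splitting} \omega=\omega_P+\Omega_0+\sum_I\varpi_I.\end{equation}
\end{theorem}
\begin{proof}
Consider a circle with $N$ arcs, indexed modulo $N$, and let $\dot L_k$ be the derivative of $L_k$ along $\tau$. The coefficient of $\d L_i$ in $\iota(\tau)\Omega_0$ is $\dot L_{i+1}-\dot L_{i+2}+\ldots-\dot L_{i+N-1}$. By \eqref{eq:torus} this sum telescopes to $-\hh(\tau_y-\tau_x)$, where $[x,y]$ is the $i$-th arc. Comparing with \eqref{eq:taucontraction}, we see that $\Omega_P-\Omega_0$ descends to a closed 2-form $\omega_P$ on $X_P$.

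Suppose $\xi\in\ker\omega_P$. Then $(\xi,0)\in\ker\Omega_P$. Lift this vector to $w\in T_mM$, and let $\delta$ be the induced variation of $u$. By \eqref{eq:wcontraction} we have $\d W_p(w)=0$, so that $\delta'(p+0)=\delta'(p-0)$ for all $p\in P$ by \eqref{eq:kink}. On each arc $[x,y]$ define
\[ v(s)=e^{-u(s)}\int_x^se^u\delta.\]
Then $vu'+v'=\delta$, and hence $D_Tv=\delta T$ on the arc. Since $\delta\lambda_I=0$, we have $v=v'=0$ and $v''=\delta'$ at both ends. Thus $v$ is of class $C^2$ on $\CC$. It solves the third order equation $D_Tv=\delta T$, whose data are smooth on all of $\CC$, so it is smooth. The vector $w-v_M$ projects to $(\xi,0)$ and does not change $u$. It therefore lies in $\ker\omega=0$, and $\xi=0$.
\end{proof}

We denote by $\Liou_P$ the Liouville measure $|\omega_P^d/d!|$ of $X_P$, where $2d=\dim X_P$, and put
\[ \vol_P=\Liou_P\otimes\prod_IdL_I.\]
By Lemma \ref{lem:fiber},
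\begin{equation}\label{eq:chart} \ol M_P=X_P\times\prod_IC_0(I).\end{equation}

\subsection{Refinement}
Define
\[ \Delta(a,b,c)=\f{a^2+b^2+c^2}{abc}.\]

\begin{lemma}\label{lem:insert}
Let $Q$ be obtained from a partition $P$ by inserting a point $p$ into the arc $I=[x,y]$. Put $a=\lambda(x,p)$, $b=\lambda(p,y)$, $c=\lambda(x,y)$. Then $\log a,\log b$ identify $A_{Q|P}$ with $A_P\times\R^2$, and
\begin{align*}
W_Q&=W_P+\Delta(a,b,c),\\
\Omega_Q&=\Omega_P+\d\log a\wedge\d\log c+\d\log c\wedge\d\log b+\d\log b\wedge\d\log a.
\end{align*}
\end{lemma}
\begin{proof}
The fiber $\D_P^1/\D_Q^1$ has coordinates $F(p)\in(x,y)$ and $F'(p)>0$. By \eqref{eq:transform} and \eqref{eq:u}, we have $a/b=\int_x^{F(p)}e^u\big/\int_{F(p)}^ye^u$, and both $a,b$ are proportional to $F'(p)^{-1/2}$. This proves the first claim.

By \eqref{eq:wronskian}, replacing the right neighbor $y$ of $x$ with $p$ increases $W_x$ by $b/(ac)$. Likewise, replacing the left neighbor of $y$ increases $W_y$ by $a/(bc)$. The new term is $W_p=c/(ab)$. This proves the formula for $W_Q$.

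Finally, $\Omega_Q-\Omega_P=\varpi_I-\varpi_{[x,p]}-\varpi_{[p,y]}$ is a form on the space of disconjugate potentials on $I$. Every tangent vector to that space is of the form $D_Tv$. Subtracting a combination of $\psi_x\psi_p,\ \psi_x\psi_y,\ \psi_p\psi_y$, we may assume that $v$ vanishes at $x,p,y$. Let $\tau_x,\tau_p,\tau_y$ be its derivatives at these points. By Lemma \ref{lem:contraction}, the contraction of our form with $\delta_v$ is
\[ \hh\big((\tau_y-\tau_x)\,\d\log c-(\tau_p-\tau_x)\,\d\log a-(\tau_y-\tau_p)\,\d\log b\big).\]
By \eqref{eq:torus}, the expression in the lemma has the same contraction.
\end{proof}

For general $P\subseteq Q$ we insert the $k$ new points one at a time, circle by circle. This gives coordinates $A_{Q|P}=A_P\times\R^{2k}$. One may picture each subdivided arc as a triangulated polygon. Its \emph{base} is the arc of $P$, its \emph{sides} are arcs of $Q$, and the intermediate arcs are its \emph{diagonals}. The coordinates on $\R^{2k}$ are the values of $\log\lambda$ on the sides and diagonals, and $W_Q-W_P$ is the sum of $\Delta$ over all triangles.

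\begin{proposition}\label{prop:volume}
If $P\subseteq Q$ are odd, then the restriction of $\vol_Q$ to $A_{Q|P}=A_P\times\R^{2k}$ is the product of $\vol_P$ and Lebesgue measure.
\end{proposition}
\begin{proof}
It suffices to insert two points on the same circle. The measure $\Liou_Q$ is the Liouville measure of $\Omega_Q$ on a level set of the functions $L_J$, for $J$ the arcs of $Q$.

If the two points lie in different arcs $I,I'$, the level set is $X_P\times\R^2$ with coordinates $L_I,L_{I'}$. The terms of the two triangles vanish on it, and $\Omega_Q=\omega_P\pm\d L_I\wedge\d L_{I'}$ by \eqref{eq:omega0}. If the two points lie in the same arc $I$, there is one diagonal $E$, and the level set is $X_P\times\R^2$ with coordinates $L_I,L_E$. Now $\Omega_0$ vanishes on it, and $\Omega_Q=\omega_P\pm\d L_I\wedge\d L_E$ by Lemma \ref{lem:insert}. In both cases the claim follows.
\end{proof}

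\section{The Gibbs measure}\label{sec:gibbs}

\subsection{The KMS condition}
Let $P$ be odd and $f\in C^\infty(X_P)$. Define $\xi_f$ by $\iota(\xi_f)\omega_P=\d f$, and regard it as a vector field on the first factor of $A_P=X_P\times\R^n$, or of \eqref{eq:chart}. The right hand side of \eqref{eq:splitting} extends $\omega$ to the piecewise smooth points of $\ol M_P$, and $\iota(\xi_f)\omega=\d f$ there. Thus $\xi_f$ is the Hamiltonian vector field of $f$ with respect to $\omega$. We put
\[ \{f,g\}=-\xi_f(g),\qquad g\in C^\infty(A_P).\]
The bracket $\{f,H\}=\p_M(f)$ is the derivative of $f$ under rotation. By \eqref{eq:wcontraction},
\begin{equation}\label{eq:fH} \{f,H\}=\Omega_P(\xi_f,\p_M)=-\xi_f(W_P),\end{equation}
which is again a function on $A_P$.

\begin{definition}\label{def:gibbs}
A measure $\mu$ on $\ol M$ is a \emph{Gibbs measure} if, for every odd $P$, the marginal $\mu_P=(\pi_P)_*(\mu|_{\ol M_P})$ is finite on compact sets and satisfies
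\[ \int_{A_P}\{f,g\}\,d\mu_P=\int_{A_P}g\,\{f,H\}\,d\mu_P\]
for all $f\in C^\infty(X_P)$ and $g\in C_c^\infty(A_P)$.
\end{definition}

\begin{lemma}\label{lem:kms}
This identity holds if and only if $e^{W_P}\mu_P$ is, locally on $X_P\times\R^n$, the product of $\Liou_P$ with some measure on $\R^n$.
\end{lemma}
\begin{proof}
By \eqref{eq:fH}, the identity reads $\int\xi_f(ge^{-W_P})\,e^{W_P}d\mu_P=0$. Taking for $f$ the coordinates of a Darboux chart, we see that $e^{W_P}\mu_P$ is invariant under translations in this chart. The converse is Liouville's theorem.
\end{proof}

\subsection{Brownian arcs}
Let $u$ be a Brownian motion on $[0,t]$, with $u(0)=0$ and variance $2$ per unit time. Define $\lambda(\cdot,\cdot)$ by \eqref{eq:u}, and write $\lambda=e^L=\lambda(0,t)$ and $\eta=\hh(u(t)-u(0))$. We use Yor's formula \cite[Theorem 4.1]{MY}. After the substitution $u(s)=2B_{s/2}$, it states that the law of $(\eta,L)$ is
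\begin{equation}\label{eq:yor} e^{-2\cosh(\eta)/\lambda}\ k_t(\lambda)\ d\eta\,dL,\end{equation}
with the Hartman--Watson function
\[ k_t(\lambda)=\f{2e^{\pi^2/t}}{\lambda\sqrt{\pi^3t}}\int_0^\infty e^{-s^2/t-2\cosh(s)/\lambda}\sinh(s)\sin(2\pi s/t)\,ds.\]
This function is non-negative and real analytic, hence positive off a discrete set. It is $O(1/\lambda)$ at infinity, and Laplace's method gives
\begin{equation}\label{eq:asymptotic} k_t(\lambda)\sim c_t\sqrt\lambda\,e^{-2/\lambda}\qquad(\lambda\to0)\end{equation}
with $c_t>0$. By \cite[Proposition 4.2]{MY} and the formula following its proof,
\begin{equation}\label{eq:laplace}
\int_\R e^{-2\cos(\alpha)/\lambda}\,k_t(\lambda)\,dL=\f{e^{\alpha^2/t}}{\sqrt{\pi t}},\qquad -\infty<\alpha^2\le\pi^2.
\end{equation}
(The case $\alpha=\pi$ follows by monotone convergence.)

Suppose two adjacent intervals carry the data $(\eta_1,a)$ and $(\eta_2,b)$. Then their union carries
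\[ \eta=\eta_1+\eta_2,\qquad c=ae^{-\eta_2}+be^{\eta_1}=e^{\eta_1}(ae^{-\eta}+b).\]
For fixed $a,b$, the map $(\eta_1,\eta_2)\mapsto(\eta,\log c)$ is thus an area preserving diffeomorphism of $\R^2$. Multiplying out, one finds
\[ \f{2\cosh\eta_1}{a}+\f{2\cosh\eta_2}{b}=\f{2\cosh\eta}{c}+\Delta(a,b,c).\]
Now divide $[0,t]$ into $N\ge2$ intervals of lengths $t_i$, with data $(\eta_i,\lambda_i)$, and triangulate as in Section \ref{sec:quotients}. By induction we obtain, for fixed $\lambda_1,\ldots,\lambda_N$,
\begin{equation}\label{eq:change}
\prod_{i=1}^Ne^{-2\cosh(\eta_i)/\lambda_i}\,d\eta_i=e^{-2\cosh(\eta)/\lambda}\,d\eta\cdot e^{-\sum\Delta}\ dL\prod_EdL_E,
\end{equation}
where $E$ ranges over the diagonals and the sum over the triangles.

The function $\lambda(\cdot,\cdot)$ does not change if $e^{-u/2}$ is multiplied by a positive affine function of $\int_0^se^u$. There is exactly one such modification $u^0$ of $u$ that lies in $C_0([0,t])$. Put
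\[ \kappa(\lambda)=\int_\R e^{-2\cosh(\eta)/\lambda}\,d\eta,\qquad \mathfrak S_t=\kappa(\lambda)^{-1}\cdot(\text{law of }u^0).\]
The pairs $(\eta_i,\lambda_i)$ are independent, with laws \eqref{eq:yor}. Applying \eqref{eq:change} and integrating over $\eta$ gives the following lemma, a variant of an observation of Matsumoto--Yor \cite{MY2}.

\begin{lemma}\label{lem:arc}
Under $\mathfrak S_t$, the distribution of $L$ is $k_t(\lambda)\,dL$. For any subdivision, the joint distribution of $\log\lambda$ on the base, the diagonals and the sides has density $e^{-\sum\Delta}\prod_ik_{t_i}(\lambda_i)$.
\end{lemma}

The next lemma is the key to uniqueness. It shows that $k_t$ can be recovered from the function $\Delta$ alone. Given $\lambda_1,\ldots,\lambda_N>0$, define a measure on $\R$ by
\[ m_{\lambda_1,\ldots,\lambda_N}=\prod_{i=1}^N\kappa(\lambda_i)^{-1}\ \Big(\int_{\R^{N-2}}e^{-\sum\Delta}\prod_EdL_E\Big)\,dL.\]

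\begin{lemma}\label{lem:clt}
Suppose $N\to\infty$, with $\lambda_i=\f tN(1+o(1))$ uniformly in $i$. Then $m_{\lambda_1,\ldots,\lambda_N}$ converges vaguely to $k_t(\lambda)\,dL$.
\end{lemma}
\begin{proof}
Let $\eta_i$ be independent random variables with densities $\kappa(\lambda_i)^{-1}e^{-2\cosh(\eta_i)/\lambda_i}$. By \eqref{eq:change}, their sum has the density
\[ h_N(\eta)=\int e^{-2\cosh(\eta)/\lambda}\ dm_{\lambda_1,\ldots,\lambda_N}.\]
The $\eta_i$ are symmetric. Rescaling by $\sqrt{\lambda_i}$ and using $2\cosh\eta\ge2+\eta^2$, we see by dominated convergence that their variances are $\hh\lambda_i(1+o(1))$ and their fourth moments are $O(\lambda_i^2)$. By Lyapunov's central limit theorem, the sum converges in law to a centered Gaussian of variance $t/2$. Since $h_N$ is decreasing on $(0,\infty)$, it follows that $h_N(\eta)\to(\pi t)^{-1/2}e^{-\eta^2/t}$ for each $\eta>0$.

By \eqref{eq:laplace}, this says that the Laplace transforms of our measures in the variable $2/\lambda$ converge on $(1,\infty)$ to that of $k_t\,dL$. The continuity theorem for Laplace transforms \cite[XIII.1, Theorem 2a]{Fe} gives the claim.
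\end{proof}

\subsection{Existence}
\begin{theorem}\label{th:existence}
There is a measure $\mu$ on $\ol M$ whose marginals, for all odd $P$, are
\begin{equation}\label{eq:marginal}
\mu_P=2^{-r/2}\ e^{-W_P}\ \prod_Ik_{|I|}(\lambda_I)\ \vol_P.
\end{equation}
It is a Gibbs measure.
\end{theorem}
\begin{proof}
For odd $P$, define a measure on \eqref{eq:chart} by
\[ \mu^P=2^{-r/2}\,e^{-W_P}\ \Liou_P\otimes\bigotimes_I\mathfrak S_{|I|}.\]
Let $Q\supseteq P$ be odd. By Lemma \ref{lem:insert} and \eqref{eq:u}, the map $\pi_Q$ is continuous on \eqref{eq:chart}. In particular, cylinder sets are Borel sets in this chart. By Lemma \ref{lem:arc}, Lemma \ref{lem:insert} and Proposition \ref{prop:volume}, the push-forward $(\pi_Q)_*\mu^P$ is the restriction to $A_{Q|P}$ of the measure \eqref{eq:marginal} for $Q$.

Consequently, two measures $\mu^P,\mu^{P'}$ agree on all cylinder sets contained in $\ol M_P\cap\ol M_{P'}$. These sets are closed under intersection, and countably many of them with finite mass cover $\ol M_P\cap\ol M_{P'}$. So the measures agree on overlaps, and they patch to a measure $\mu$. It is a Gibbs measure by Lemma \ref{lem:kms}.
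\end{proof}

The factor $2^{-r/2}$ is a convention, chosen to match the $\zeta$-regularization in Theorem B.

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem A]
Let $\mu$ be the measure just constructed, and let $\nu$ be any Gibbs measure. Fix an odd partition $P$ with $n$ arcs. Let $B=U\times J\subseteq A_P$, where $U\subseteq X_P$ is open, connected and relatively compact, and $J\subseteq\R^n$ is a bounded open box. The restriction $\nu^B$ of $\nu$ to $\pi_P^{-1}(B)$ is finite. We claim that $\nu_P|_B$ is a multiple of $\mu_P|_B$.

For odd $N\ge3$, let $Q$ be the odd partition obtained by cutting each arc $I$ into $N$ equal parts, with $\lambda$-values $\lambda_{I,1},\ldots,\lambda_{I,N}$. The pre-image of $B$ in $A_{Q|P}$ is
\[ S\times\R^{nN},\qquad S=B\times\R^{n(N-2)}.\]
Here $\R^{nN}$ records the sides and $\R^{n(N-2)}$ the diagonals. By Proposition \ref{prop:volume}, the measure $\Liou_Q$ on each slice $S\times\{\text{point}\}$ is the same measure $\sigma=\vol_P\otimes\prod_EdL_E$. By Lemma \ref{lem:kms}, the measure $e^{W_Q}\nu_Q$ is locally the product of $\sigma$ with a measure on $\R^{nN}$. Since $S$ is connected, this holds on all of $S\times\R^{nN}$.

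We now use $W_Q=W_P+\sum\Delta$ and integrate over the diagonals. It follows that under $\nu^B$, the conditional law of $\pi_P$ given all the $\lambda_{I,i}$ is the probability measure $\rho_N$ on $B$ proportional to
\begin{equation}\label{eq:conditional}
e^{-W_P}\ \Liou_P\otimes\bigotimes_Im_{\lambda_{I,1},\ldots,\lambda_{I,N}}.
\end{equation}
Thus, for $\phi\in C_c(B)$,
\[ \int_B\phi\ d\nu_P=\int\rho_N(\phi)\ d\nu^B.\]

At \emph{every} point of $\ol M_P$, the functions $u$ are uniformly continuous. Hence \eqref{eq:u} gives $\lambda_{I,i}=\f{|I|}N(1+o(1))$, uniformly in $i$. By Lemma \ref{lem:clt}, and since the limit measure does not charge the boundary of $J$,
\[ \rho_N(\phi)\longrightarrow\mu_P(B)^{-1}\int_B\phi\ d\mu_P\]
at every point. The claim follows by bounded convergence.

Since $\mu_P$ has full support, we conclude that $\nu_P=c_P\,\mu_P$ for a locally constant function $c_P$ on $A_P$. For any odd $Q\supseteq P$, the pre-image of $B$ in $A_{Q|P}$ is connected, so $c_Q$ is constant on it. Comparing masses, this constant equals $c_P|_B$. The functions $c_P\circ\pi_P$ therefore define a locally constant function $c$ on $M$, which is constant because $M$ is connected. Thus $\nu$ and $c\mu$ agree on cylinder sets. Countably many cylinder sets of finite mass cover $\ol M$, and so $\nu=c\mu$.
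\end{proof}

\begin{remark}
The argument also exhibits $\mu$, with its normalization, as a limit of finite-dimensional Gibbs measures. For $Q$ as in the proof, identify $X_Q$ with the level set in $A_Q$ on which $\lambda_J=|J|$ for all arcs $J$, and equip it with
\[ 2^{-r/2}\prod_J\kappa(|J|)^{-1}\ e^{-W_Q}\Liou_Q.\]
Restrict to $A_{Q|P}$ and push forward to $A_P$. The result is $2^{-r/2}$ times \eqref{eq:conditional}, and it converges vaguely to $\mu_P$. The normalizing constants do not depend on $M$.
\end{remark}

\section{Spaces with energy bounded below}\label{sec:positive}

\subsection{Positive Hill operators}
In this subsection we consider a single circle, of length $\beta$. We call a potential $T$ \emph{positive} if every closed interval of length less than $\beta$ is disconjugate. By Sturm's theory, this is equivalent to
\begin{equation}\label{eq:sturm}
\int_x^{x+\beta}\big((\phi')^2-T\phi^2\big)\ge0\quad\text{ whenever }\phi(x)=\phi(x+\beta)=0.
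\end{equation}
The next two lemmas are essentially known \cite{BFP}. We include proofs in the form that we need.

\begin{lemma}\label{lem:bounded}
The energy is bounded below on the orbit of $T$ if and only if $T$ is positive. In this case $H\ge-\pi^2/\beta$.
\end{lemma}
\begin{proof}
Positivity is a property of the orbit. Adding the inequalities \eqref{eq:sturm} for $\sin(\pi x/\beta)$ and $\cos(\pi x/\beta)$ gives the bound.

Conversely, the energy of $T\cdot F$ is $\int((\phi')^2-T\phi^2)$, where $\phi^2=F'\circ F^{-1}$. Every positive periodic $\phi$ with $\int\phi^{-2}=\beta$ arises in this way. If $T$ is not positive, this quadratic form is negative on some smooth $\phi_0$ supported in a proper subinterval of the circle. Take $\phi=c\,(\phi_0^2+\epsilon^2)^{1/2}$. As $\epsilon\to0$, the constraint forces $c\to\infty$, and the energy tends to $-\infty$.
\end{proof}

Put $v_T(x)=\lambda(x,x+\beta)$. By \eqref{eq:transform}, this periodic function transforms as a vector field.

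\begin{lemma}\label{lem:trichotomy}
A positive potential $T$ is of one of three types.
\begin{enumerate}
\item \emph{Stable:} $v_T>0$. For any point $p$ there is a unique $F\in\D_{\{p\}}$ with $T=T_0\cdot F$ and $T_0$ constant. Here $T_0<\pi^2/\beta^2$.
\item \emph{Disk type:} $v_T=0$. For any set $P$ of three points there is a unique $F\in\D_P$ with $T=(\pi^2/\beta^2)\cdot F$.
\item \emph{Parabolic:} $v_T$ has exactly one zero on the circle, and the monodromy has trace $-2$. These potentials form one orbit $\O_{\on{par}}$, whose closure contains the constant $\pi^2/\beta^2$.
\end{enumerate}
In the first two cases, $F$ depends smoothly on $T$.
\end{lemma}
\begin{proof}
Choose a basis of solutions $\Psi\colon\R\to\R^2$ with $\lambda(x,y)=\det(\Psi(x),\Psi(y))$, and let $h$ be its monodromy. Then $v_T=\det(\Psi,h\Psi)$, so $D_Tv_T=0$. Positivity gives $v_T\ge0$.

Suppose $v_T>0$. Then $T$ is constant if and only if $v_T$ is constant. So $F$ is determined by the condition that $F'$ be proportional to $1/v_T$. The bound on $T_0$ holds because intervals of length $\beta$ are disconjugate.

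Suppose $v_T(x_0)=0$. Then $\Psi$ turns through an angle of exactly $\pi$ on $[x_0,x_0+\beta]$. The quadratic form $\det(\cdot,h\,\cdot)$ is therefore non-negative and degenerate, and $h$ has a negative eigenvalue. If the form is zero, then $h=-1$. Otherwise $-h$ is unipotent, in a conjugacy class fixed by the sign of the form, and $\Psi$ crosses its eigenline once per period. In both cases the lift of $h$ to $\wt{\on{SL}}(2,\R)$ is determined. Orbits are classified by the conjugacy class of this lift \cite[Section 3]{AM1}, so each case gives one orbit.

For $h=-1$, the diffeomorphism $F$ is the developing map, normalized at three points. For the last claim in (3), let $\Psi_0$ be a basis of solutions for $\pi^2/\beta^2$, and let $N$ be nilpotent. The projectivized curves $\exp(\epsilon xN)\Psi_0(x)$, for small $\epsilon$ of the appropriate sign, are developing maps of parabolic potentials converging to $\pi^2/\beta^2$.
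\end{proof}

\subsection{Divergence}
We return to a space $M$ with $r$ circles, and write $T_j=T|_{\CC_j}$. By Lemma \ref{lem:bounded}, $H$ is bounded below on $M$ if and only if all the $T_j(m)$ are positive.

\begin{proposition}\label{prop:divergence}
If $H$ is not bounded below, then $Z=\infty$.
\end{proposition}
\begin{proof}
Suppose $T_j(m)$ is not positive. Then there is an $x$ such that the first zero $z_1>x$ of $\psi_x$ satisfies $z_1<x+\beta_j$. Choose $p\in(x,z_1)$, and $z$ slightly larger than $z_1$. Then $[x,p]$ and $[p,z]$ are disconjugate, while $\lambda(x,z)<0$. Adding points outside $[x,z]$, we obtain an odd partition $P$ with $m\in M_P$ and $W_p(m)<0$.

Let $B$ be a relatively compact neighborhood of $\pi_P(m)$ on which $W_p\le-\epsilon<0$. Let $B_s$ be its translate by the element of $\R^P$ with $\tau_p=s$ and all other entries zero. This translation preserves $\vol_P$. By \eqref{eq:torus}, it multiplies $W_p$ by $e^s$ and the two adjacent $\lambda_I$ by $e^{-s/2}$, and it leaves the other factors of \eqref{eq:marginal} unchanged. By \eqref{eq:asymptotic}, there are constants $c,C>0$ with
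\[ Z\ge\mu_P(B_s)\ge c\,\exp\big(\epsilon e^s-Ce^{s/2}\big)\]
for large $s$. Let $s\to\infty$.
\end{proof}

\subsection{Rigidity of the disk}
\begin{proposition}\label{prop:rigid}
Suppose that the action descends to $\prod_j\Diff_+(\CC_j)$, and that $H$ is bounded below. If $T_j$ is of disk type at one point of $M$, then it is of disk type at every point.
\end{proposition}
\begin{proof}
Write $\beta=\beta_j$, and choose $m$ with $T_j(m)=\pi^2/\beta^2$. Let $K\cong\PSL(2,\R)$ be the stabilizer of this potential in $\Diff_+(\CC_j)$. Its Lie algebra is spanned by the vector fields $v=\sin^2(\pi x/\beta+c)$, $c\in\R$. By \eqref{eq:sturm}, the Hamiltonian $-\int T_jv$ of each such $v$ attains its minimum at $m$. Hence $m$ is fixed by $K$, and the Hessians
\[ q_v(w,w')=\omega(v.w,w'),\qquad w,w'\in T_mM,\]
are positive semi-definite. Here $v.w$ denotes the linearized action. The vector field $1-v$ is of the same form as $v$. If $w$ is invariant under the rotations of $\CC_j$, then $q_v(w,w)+q_{1-v}(w,w)=0$. So $w$ lies in the kernel of $q_v$, and $v.w=0$. Thus every rotation invariant vector in $T_mM$ is $K$-invariant.

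Let $P$ consist of three equally spaced points on each circle. By positivity $M_P=M$, so $X_P$ is connected. Every vector field on $\CC_j$ is the sum of an element of $\on{Lie}(K)$ and a vector field vanishing on $P$. The kernel of $T_mM\to V=T_{[m]}X_P$ is therefore spanned by the $v_M(m)$ with $v$ vanishing on $P\setminus\CC_j$, and it is $K$-invariant. So $V$ is a finite-dimensional representation of $\PSL(2,\R)$. By averaging, a rotation invariant vector in $V$ lifts to one in $T_mM$, and hence it is $K$-invariant. But every irreducible summand of $V$ contains a non-zero rotation invariant vector. It follows that $K$ acts trivially on $V$.

The rotation $R$ of $\CC_j$ by $\beta/3$ normalizes $\D_P$, so it acts on $X_P$. Since the action descends, $R^3$ acts as the identity. Also, $R$ fixes $[m]$, with trivial differential. A diffeomorphism of finite order of a connected manifold with these properties is the identity. Consequently, for every $m'\in M$ there is $F\in\D_P$ with $m'\cdot R=m'\cdot F$. So the stabilizer of $T_j(m')$ contains an element that permutes $P\cap\CC_j$ cyclically.

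Applying this to all points in the orbit of $m'$, we find that \emph{every} triple of points on $\CC_j$ is permuted cyclically by some element of the stabilizer of $T_j(m')$. The stabilizer preserves $v_T$. In the stable case it is conjugate to the group of rotations, and in the parabolic case it has a fixed point. Neither is possible, so $T_j(m')$ is of disk type.
\end{proof}

\subsection{Cross-sections}
Call $M$ \emph{split} if for each $j$, either $T_j$ is stable on all of $M$, or it is of disk type on all of $M$. In this case, let $P_0$ be a partition with one point on each stable circle and three points on each circle of disk type. Then $M_{P_0}=M$.

\begin{proposition}\label{prop:cross}
If $M$ is split, then $Y=\{m\colon T(m)\text{ is locally constant}\}$ is a finite-dimensional symplectic submanifold of $M$. The map $Y\times\D_{P_0}\to M$ is a diffeomorphism, and $Y\to X_{P_0}$ is a symplectomorphism.
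\end{proposition}
\begin{proof}
Lemma \ref{lem:trichotomy} gives a smooth $\D_{P_0}$-equivariant map $F\colon M\to\D_{P_0}$ with $Y=F^{-1}(\on{id})$. The map $m\mapsto m\cdot F(m)^{-1}$ descends to a smooth section $X_{P_0}\to M$ with image $Y$. By \eqref{eq:splitting}, the difference $\omega-\omega_{P_0}$ is a sum of 2-forms, each of which is pulled back under one of the maps $T_j$. On $Y$ this map takes values in a line, so these forms vanish on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The moment map is proper, so its image is closed. If $T_j$ were parabolic at some point, then by Lemma \ref{lem:trichotomy} it would be of disk type at another point. This contradicts Proposition \ref{prop:rigid}. By the same proposition, $M$ is split.

The rotations preserve $Y$, and they act with the proper moment map $(-\beta_jT_j)_j$. By Proposition \ref{prop:cross}, $M$ is the quotient of $Y\times\prod_j\Diff_+(\CC_j)$ by the product of the stabilizers of the constants. These are the rotation groups for the stable circles, and the groups $\PSL(2,\R)$ for the circles of disk type. The latter act trivially on $Y$, by the first step in the proof of Proposition \ref{prop:rigid}. This gives the stated description. The form $\omega$ is determined by its restriction to $Y$, invariance, and \eqref{eq:moment}.
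\end{proof}

\begin{remark}
Conversely, let $Y$ be a connected Hamiltonian space for the torus $\prod_j\CC_j$, with proper moment map $(-\beta_jT_j)_j$ satisfying $T_j<\pi^2/\beta_j^2$. Any compact connected Hamiltonian torus space qualifies, after a shift of its moment map. On $(Y\times\D)/\R^r=Y\times\D_{P_0}$ put $\omega=\omega_Y+\sum_I\varpi_I$. By Lemma \ref{lem:contraction}, condition \eqref{eq:moment} holds for $v$ vanishing on $P_0$. It also holds for the rotations along $Y$, and hence for all $v$ everywhere. The form is weakly non-degenerate, since $D_T$ annihilates only the locally constant vector fields for these $T$.

The moment map is proper. Indeed, along a sequence for which $T$ converges, the traces of the monodromies are bounded. So the $Y$-components have a convergent subsequence. The limit of $T$ is then positive with traces $>-2$, hence stable, and the $\D_{P_0}$-components converge as well.
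\end{remark}

\section{The Duistermaat--Heckman formula}\label{sec:dh}

\subsection{Reduction to the cross-section}
The following result needs neither properness nor descent of the action.

\begin{theorem}\label{th:reduction}
If $M$ is split, then the push-forward of $\mu$ to $X_{P_0}=Y$ is
\[ \prod_{j=1}^r\f1{\sqrt{2\pi\beta_j}}\ \prod_{j\text{ of disk type}}\f1{\beta_j}\ \cdot\ e^{-H}\Liou_Y.\]
\end{theorem}
\begin{proof}
We integrate \eqref{eq:marginal} over the $L_I$, one circle at a time, at a given point of $Y$. Write $\beta=\beta_j$, and let $H_j=-\beta T_j$ be the contribution of this circle to $H|_Y$.

On a stable circle there is a single arc. With notation from the proof of Lemma \ref{lem:trichotomy},
\begin{equation}\label{eq:onepoint}
W_p=\f{\det(h^{-1}\Psi(p),h\Psi(p))}{\lambda^2}=\f{\on{tr}h}{\lambda}.
\end{equation}
Here $\on{tr}h=2\cos\alpha$ with $\alpha^2=\beta^2T_j$. By \eqref{eq:laplace}, the integral is $(\pi\beta)^{-1/2}e^{-H_j}$.

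On a circle of disk type there are three arcs, of lengths $t_1,t_2,t_3$ and with $\lambda$-values $a,b,c$. Since $h=-1$, the three terms $W_p$ add up to $\Delta(a,b,c)$. By Lemma \ref{lem:arc}, the integral of $e^{-\Delta}k_{t_1}(a)k_{t_2}(b)$ over $\log a,\log b$ is $k_{t_1+t_2}(c)$. It remains to compute $\int k_{t_1+t_2}k_{t_3}\,dL$. We use the Parseval formula for the Kontorovich--Lebedev transform \cite[Chapter 2]{Yak}: for $f,g\in L^2(dx/x)$,
\[ \int_0^\infty fg\,\f{dx}x=\f2{\pi^2}\int_0^\infty\hat f(s)\hat g(s)\,s\sinh(\pi s)\,ds,\qquad \hat f(s)=\int_0^\infty K_{is}(x)f(x)\f{dx}x.\]
Take $x=2/\lambda$. Since $2K_{is}(x)=\int_\R e^{-x\cosh\eta+is\eta}d\eta$, the law \eqref{eq:yor} gives $\hat k_t(s)=\hh\mathbb E(e^{is\eta})=\hh e^{-s^2t/4}$. Hence our integral is
\[ \f1{2\pi^2}\int_0^\infty e^{-s^2\beta/4}s\sinh(\pi s)\,ds=\f{e^{\pi^2/\beta}}{\beta\sqrt{\pi\beta}}=\f{e^{-H_j}}{\beta\sqrt{\pi\beta}}.\]
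Multiplying these contributions by $2^{-r/2}$ gives the result.
\end{proof}

\subsection{The fixed point formula}
We normalize equivariant Euler classes, evaluated on $\p$, in such a way that the Duistermaat--Heckman formula \cite{DH} for a compact manifold reads
\begin{equation}\label{eq:dh}
\int_Ye^{-H}e^\omega=\sum_Fe^{-H(F)}\int_F\f{e^\omega}{\Eul(\nu^Y_F)}.
\end{equation}
Here $\nu_F^Y$ is the normal bundle of $F$ in $Y$. A trivial line bundle on which $\p$ makes $n/\beta$ turns per unit time, and on which $H$ has positive Hessian, then has Euler class $n/\beta$.

Let $M$ be as in Theorem C. At a critical point of $H$ we have $\p_M=0$, and hence $T'=0$. So the critical set lies in $Y$, and it is the critical set of $H|_Y$. The normal bundle of $Y$ in $M$ is trivial. It is spanned by the Fourier modes $v$ of order $n$ on the circles $\CC_j$, where $n\ge1$ for stable circles and $n\ge2$ for circles of disk type. The Hessian of $H$ on such a mode is
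\[ \int\big(\hh(v'')^2-2T_j(v')^2\big)=2\Big(\f{\pi^2n^2}{\beta_j^2}-T_j\Big)\int(v')^2>0.\]
Thus the Euler class of $\nu_F$ is formally $\Eul(\nu_F^Y)\prod_j\prod_n(n/\beta_j)$. The $\zeta$-regularized value of $\prod_{n\ge1}(n/\beta)$ is $\beta^{-\zeta(0)}e^{-\zeta'(0)}=\sqrt{2\pi\beta}$, so that
\begin{equation}\label{eq:zeta}
\Eul_\zeta(\nu_F)=\Eul(\nu_F^Y)\ \prod_{j=1}^r\sqrt{2\pi\beta_j}\prod_{j\text{ of disk type}}\beta_j.
\end{equation}

\begin{proof}[Proof of Theorem B]
If $H$ is not bounded below, then $Z=\infty$ by Proposition \ref{prop:divergence}. Otherwise Theorem C applies. By Theorem \ref{th:reduction} and \eqref{eq:zeta}, it remains to verify \eqref{eq:dh} for the possibly non-compact manifold $Y$. Results of this kind are due to Prato--Wu \cite{PW}. We give the short argument.

Let $\mathfrak t$ be the Lie algebra of the closure of the flow of $\p$ in the torus of rotations. The components of the moment map on $Y$ are bounded below and jointly proper. Hence the Hamiltonian $H_\xi$ of any $\xi\in\mathfrak t$ near $\p$ is proper and bounded below. Each component of the zero set of $\xi_Y$ contains a critical point of $H$, namely a minimum of $H$ on that component. The critical set is compact, so only finitely many weights occur in its normal bundle, and none of them vanishes on $\xi$ near $\p$. Thus $H_\xi$ has the same critical set as $H$.

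Suppose $\xi$ generates a circle. Apply \eqref{eq:dh} to the compact orbifold obtained by symplectic cutting \cite{Le} at a large level $a$. The integral of $e^{-H_\xi}e^\omega$ over $\{H_\xi\le a\}$ is the sum over the $F$, plus the contribution of the reduced space at level $a$. The reduced symplectic class is affine in $a$, so this contribution is $e^{-a}$ times a polynomial in $a$. Letting $a\to\infty$, we obtain \eqref{eq:dh} for $H_\xi$.

Such $\xi$ are dense near $\p$. The integral is a convex function of $\xi$, so it is finite and continuous near $\p$. The formula for $H$ follows.
\end{proof}

\subsection{Coadjoint orbits}
\begin{corollary}\label{cor:orbits}
Every coadjoint orbit in the space of Hill potentials on $\R/\beta\Z$ has a Gibbs measure, unique up to a constant. Its mass is
\[ Z=\begin{cases}
(2\pi\beta)^{-1/2}\,e^{\beta T_0}&\text{for the orbit of a constant }T_0<\pi^2/\beta^2,\\
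(2\pi\beta)^{-1/2}\,\beta^{-1}e^{\pi^2/\beta}&\text{for the orbit of }\pi^2/\beta^2,\\
(2\pi\beta)^{-1/2}\,e^{\pi^2/\beta}&\text{for }\O_{\on{par}},\\
\infty&\text{for all other orbits.}
\end{cases}\]
\end{corollary}
\begin{proof}
By Theorem A, Proposition \ref{prop:divergence} and Theorem \ref{th:reduction}, only $M=\O_{\on{par}}$ remains. Fix $T\in M$, and let $P=\{p\}$. Then $T\cdot F$ lies in $\ol M_P$ unless $F(p)$ is a zero of $v_T$. For a partition $Q\ni p$ with three points we have $\ol M_Q=\ol M$, and this exceptional condition defines a hypersurface in $A_Q$. So $\ol M_P$ has full measure.

The stabilizer of $T$ contains the flow of $v_T$ and the translation by $\beta$. It therefore acts transitively on $\{v_T>0\}\subseteq\R$, and $X_P$ is a point. Now use \eqref{eq:onepoint} and \eqref{eq:laplace}, with $\alpha=\pi$.
\end{proof}

The energy has no critical points on $\O_{\on{par}}$. Hence properness cannot be omitted from Theorem B.

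\section{Jackiw--Teitelboim gravity}\label{sec:jt}
Let $\Sigma$ be a compact, connected, oriented surface with boundary $\CC$, and let $\M(\Sigma)$ be its moduli space of hyperbolic structures with ideal boundary. By \cite[Theorems A and B]{AM2} and Examples \ref{ex:finite}, this is a connected Hamiltonian Virasoro space of finite type. So Theorem A applies.

\begin{proof}[Proof of Theorem D]
If $\Sigma$ is a disk, then $\M(\Sigma)$ is the orbit of $\pi^2/\beta^2$. By Corollary \ref{cor:orbits}, its mass is $2^{3/2}Z_{0,1}$.

In all other cases, the $j$-th end of a hyperbolic structure is a funnel, bounded by a closed geodesic of some length $\ell_j>0$. The potential $T_j$ lies in the orbit of the constant $-\ell_j^2/(4\beta_j^2)$, see \cite[Section 8]{AM2}. Hence $\M(\Sigma)$ is split, with all circles stable, and
\[ H|_Y=\sum_j\f{\ell_j^2}{4\beta_j}.\]

For the cylinder, $Y=\R_{>0}\times\R/\Z$ with coordinates $\ell,\theta$. The rotation in $\theta$ has Hamiltonian $\ell^2/4$, so the Liouville measure is $\hh\ell\,d\ell\,d\theta$. Theorem \ref{th:reduction} gives
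\[ Z=\f1{2\pi\sqrt{\beta_1\beta_2}}\int_0^\infty e^{-\f{\ell^2}4(\beta_1^{-1}+\beta_2^{-1})}\ \f{\ell\,d\ell}2=Z_{0,2}.\]

If $\chi(\Sigma)<0$, then $Y$ is the moduli space of hyperbolic surfaces with geodesic boundary and a marked point $\theta_j\in\R/\Z$ on each boundary component. The Wolpert formula \cite[Theorem D]{AM2} restricts to
\[ \omega|_Y=\f12\sum_{i=1}^{3g-3+r}\d l_i\wedge\d t_i-\f12\sum_{j=1}^r\ell_j\,\d\ell_j\wedge\d\theta_j,\]
where $l_i,t_i$ are the interior Fenchel--Nielsen coordinates. The volume $V_{g,r}$ is defined using the form $\sum\d l_i\wedge\d t_i$. So the push-forward of $\Liou_Y$ under the boundary lengths is
\[ 2^{-(3g-3+2r)}\ V_{g,r}(\ell_1,\ldots,\ell_r)\prod_j\ell_j\,d\ell_j.\]
By Theorem \ref{th:reduction},
\[ Z=2^{r/2-(3g-3+2r)}Z_{g,r}=2^{3\chi(\Sigma)/2}Z_{g,r}.\]
This is finite, since $V_{g,r}$ is a polynomial \cite{Mi}.
\end{proof}

The proof also describes the Gibbs probability measure itself. For $\chi(\Sigma)<0$, the compact core is distributed according to the Weil--Petersson measure, with boundary lengths weighted by $\prod_j\ell_je^{-\ell_j^2/4\beta_j}d\ell_j$. Given the point of $Y$, the boundary parametrizations are independent, with laws proportional to $e^{-2\cosh(\ell_j/2)/\lambda}\,\mathfrak S_{\beta_j}$. By Theorem A, all of this is forced by the symplectic form and the energy.

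\end{document}
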